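\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\let\eps\varepsilon
\DeclareMathOperator{\DISC}{DISC}
\DeclareMathOperator{\EXP}{EXP}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathrm e}

\begin{document}

\title{Perfect matchings in hypergraph expanders of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hypergraphs, perfect matchings, pseudorandomness, expanders}
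\subjclass[2020]{05C65 (primary), 05C48, 05C70 (secondary)}

\begin{abstract}
Consider a $k$-uniform hypergraph on $n$ vertices, where $k\mid n$, whose minimum degree is at least a fixed fraction of its average degree. We prove that if it satisfies an expander mixing inequality with a sufficiently small constant error, then it has a perfect matching. We also count its perfect matchings up to a factor $(1\pm\gamma)^n$. No lower bound on the density is imposed, and the degrees may be bounded. In particular, the eigenvalue condition $\lambda\le\eps p^{k/2+1}n^{k/2}$ of H\`an, Han and Morris can be weakened to $\lambda\le\eps pn^{k/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Which substructures are forced by an even distribution of edges? This question goes back to Thomason~\cite{Th} and to Chung, Graham and Wilson~\cite{CGW}. For substructures of fixed size in sparse hosts, counting lemmas were proved for graphs in~\cite{KRS,CFZ}, and for linear hypergraphs by Kohayakawa, Mota, Schacht and Taraz~\cite{KMST}. The most basic spanning substructure is a perfect matching. In graphs it is handled by classical matching theory: a regular graph of even order whose nontrivial eigenvalues are a small fraction of its degree has a perfect matching, whatever the degree is (see~\cite{KS}). No such theory is available for hypergraphs. Very sparse \emph{random} hypergraphs have perfect matchings, by theorems of Cooper, Frieze, Molloy and Reed~\cite{CFMR} and of Johansson, Kahn and Vu~\cite{JKV}. Ehard, Glock and Joos~\cite{EGJ} asked for pseudorandomness conditions that give this conclusion deterministically. We show that the direct analogue of the condition for graphs suffices, at every degree.

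Let $H=(V,E)$ be a $k$-uniform hypergraph (a \emph{$k$-graph}) on $n$ vertices. For $A_1,\dots,A_k\subseteq V$, let $e(A_1,\dots,A_k)$ count the tuples in $A_1\times\dots\times A_k$ that form an edge. For $u\ne v$, let $\deg(u,v)$ count the edges containing both $u$ and $v$. Put $\deg(v,v)=0$ and $\deg(A,B)=\sum_{u\in A,v\in B}\deg(u,v)$. Throughout, the density $p>0$ and the degree $d>0$ are related by
\[
d=\frac{pn^{k-1}}{(k-1)!}.
\]

\begin{property}[Discrepancy Property]
The $k$-graph $H$ satisfies $\DISC(\eps,p)$ if, for all $A_1,\dots,A_k\subseteq V$,
\[
\big|e(A_1,\dots,A_k)-p|A_1|\cdots|A_k|\big|\le\eps pn^k.
\]
\end{property}

\begin{property}[Expansion Property]
The $k$-graph $H$ satisfies $\EXP(\eps,d)$ if, for all $A\subseteq V$,
\[
\deg(A,A)\le kd|A|\Big(\frac{|A|}{n}+\eps\Big).
\]
\end{property}

The first property concerns only sets of linear size. The second says that few of the edges meeting a small set meet it twice.

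\begin{definition}
A $k$-graph is a \emph{$(d,\alpha,\eps)$-expander} if it has minimum degree at least $\alpha d$ and satisfies $\DISC(\eps,p)$ and $\EXP(\eps,d)$.
\end{definition}

Since $e(A,A,V,\dots,V)=(k-2)!\deg(A,A)$, both properties follow if all $A_1,\dots,A_k\subseteq V$ satisfy the mixing inequality
\begin{equation}\label{eq:mixing}
\big|e(A_1,\dots,A_k)-p|A_1|\cdots|A_k|\big|\le\eps pn^{k-1}\sqrt{|A_1||A_2|}.
\end{equation}
Inequalities of this form were considered by Bilu and Hoory~\cite{BH}. For $k=2$, this is the conclusion of the expander mixing lemma for $(n,d,\eps d)$-graphs.

Near-regularity and small codegrees give almost perfect matchings~\cite{FR}, and a suitable notion of expansion gives perfect fractional matchings~\cite{DK}. Perfect matchings were obtained by Lenz and Mubayi~\cite{LM} in dense quasirandom $k$-graphs and in certain sparse $3$-graphs, and by Eberhard, Manners and Mrazovi\'c~\cite{EMM} in quasirandom Latin squares. The closest result to ours is due to H\`an, Han and Morris~\cite{HHM}: \textsl{for all $k\ge3$ and $\alpha>0$ there is $\eps>0$ such that, if $n$ is large and divisible by~$k$, the minimum degree of $H$ is at least $\alpha d$, and $e(A_1,\dots,A_k)=(1\pm\eps)p\prod|A_i|$ whenever $\prod|A_i|\ge\eps p^kn^k$, then $H$ has a perfect matching.} This hypothesis needs no analogue of $\EXP$. However, it forbids independent sets of size $pn$, while the deletion method gives one of size $\Omega(p^{-1/(k-1)})$. It therefore forces $d=\Omega(n^{k-2+1/k})$, and in particular it excludes linear hypergraphs. Our main result places no restriction on $d$.

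\begin{theorem}\label{thm:main}
For all $k\ge2$ and $0<\alpha,\gamma<1$ there are $\eps>0$ and $n_0$ such that the following holds for every $n\ge n_0$ divisible by $k$ and every $d>0$.

If an $n$-vertex $k$-graph $H$ is a $(d,\alpha,\eps)$-expander, then it has a perfect matching. Moreover, the number $\Phi(H)$ of its perfect matchings satisfies
\[
\Big(\frac{(1-\gamma)d}{\ee^{k-1}}\Big)^{n/k}\le\Phi(H)\le\Big(\frac{(1+\gamma)d}{\ee^{k-1}}\Big)^{n/k}.
\]
\end{theorem}

It is necessary that $\eps$ be small, as one sees from the $k$-graph of all $k$-sets that meet a fixed set of odd size, close to $n/2$, in an even number of vertices. The upper bound is the easy part of the theorem (see~\cite{Lu} for a general bound of this type).

Let $p=k!|E|/n^k$, so that $d$ is the average degree. The \emph{second eigenvalue} $\lambda(H)$, which originates in~\cite{FW}, is the spectral norm of the adjacency tensor of $H$ minus $p$ times the all-ones tensor. The left-hand side of~\eqref{eq:mixing} is at most $\lambda(H)\prod|A_i|^{1/2}$. Theorem~\ref{thm:main} therefore has the following consequence.

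\begin{corollary}\label{cor:eig}
For all $k\ge2$ and $\alpha>0$ there is $\eps>0$ such that the following holds for all sufficiently large $n$ divisible by $k$. An $n$-vertex $k$-graph $H$ of density $p>0$ with minimum degree at least $\alpha d$ and $\lambda(H)\le\eps pn^{k/2}$ has a perfect matching.
\end{corollary}

The first eigenvalue is at least $pn^{k/2}$, so this asks only for a constant spectral gap. The earlier conditions were $\lambda(H)\le\eps p^{16}n^{3/2}$ for $3$-graphs of large minimum codegree~\cite{LM}, and $\lambda(H)\le\eps p^{k/2+1}n^{k/2}$ in general~\cite{HHM}.

The standard route to perfect matchings is the absorbing method~\cite{RRS}. It starts by finding, for a given $k$-set $X$, small sets $A$ such that both $A$ and $A\cup X$ span perfect matchings. For $k\ge3$, a first moment calculation shows that in a random $k$-graph of bounded average degree a typical $X$ has no such $A$ of size $o(n)$. We instead obtain one absorbing set of linear size, by following the density of a \emph{family} of vertex sets. If adding an edge to the members of the family does not increase its density by a constant factor, then the family is almost invariant under adding arbitrary vertices. In that case we can intersect several translates of the family and lose only a factor of two. Each such intersection increases the absorbing capacity by one. As the density cannot exceed~$1$, we can perform linearly many intersections.

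Repeated intersection of translates is the idea behind Szemer\'edi's cube lemma~\cite{Sz}, where the density is squared at each step. The graphs on vertex sets that underlie our argument are variants of Kikuchi graphs~\cite{WEM}. For random hypergraphs, Kothari~\cite{Ko} compared their spectra with those arising from complete hypergraphs. We also use a form of Montgomery's robustly matchable templates~\cite{Mo}.

Section~\ref{sec:aux} contains the statement of the Absorbing Lemma and three lemmas needed to prove and apply it. The dichotomy described above, which we call the Intersection Lemma, is the subject of Section~\ref{sec:int}. The Absorbing Lemma and Theorem~\ref{thm:main} are proved in Section~\ref{sec:proof}, and Section~\ref{sec:concl} discusses applications and open problems.

\section{Auxiliary results}\label{sec:aux}

The main step towards Theorem~\ref{thm:main} uses the Discrepancy Property alone.

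\begin{lemma}[Absorbing Lemma]\label{lem:absorb}
For every $k\ge2$ there are $c,\theta\in(0,1)$ such that the following holds for sufficiently large $n$ and all $p>0$. If an $n$-vertex $k$-graph $H$ satisfies $\DISC(\theta,p)$, then there are disjoint sets $A,Z\subseteq V$ and an integer $r$ with $r\ge cn$ and $|Z|-r\ge cn$ such that $H[A\cup Z']$ has a perfect matching for every $Z'\in\binom Zr$.
\end{lemma}

We postpone the proof to Section~\ref{sec:proof}. The next fact is immediate from the definitions.

\begin{fact}\label{fact:basic}
If $H$ satisfies $\DISC(\eps,p)$, then every set of $xn$ vertices spans $(x^k\pm\eps)dn/k$ edges. If $H$ satisfies $\EXP(\eps,d)$ and $n\ge2/\eps$, then $\deg(u,v)\le2k\eps d$ for all $u,v\in V$.
\end{fact}

\subsection{Consequences of expansion}
We first find a place for the absorbing set that leaves every vertex with half of its edges.

\begin{lemma}\label{lem:thin}
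Let $0<\alpha\le1$, $0<\sigma\le\alpha/(2^{11}k^2)$, $\eps\le\alpha/(8k)$ and $n\ge2/\eps$. Every $(d,\alpha,\eps)$-expander on $n$ vertices has a set $W$ of $\lceil\sigma n\rceil$ vertices such that $\deg(v,W)\le\deg(v)/2$ for all $v\in V$.
\end{lemma}

\begin{proof}
Put $q_v(u)=\deg(u,v)/\deg(v)$. Then $\sum_uq_v(u)=k-1$, and $q_v(u)\le1/4$ by Fact~\ref{fact:basic}. The average degree is at most $2d$, so the set $V_0$ of vertices of degree at most $4d$ has size at least $n/2$. For $u\in V_0$ we have $\sum_vq_v(u)\le4k/\alpha$.

Select each vertex of $V_0$ independently with probability $\tau=4\sigma$. For each $v\in V$, fix an ordering of $V_0$ along which $q_v$ is nondecreasing. Say that $v$ \emph{rejects} $u$ if the sum of $q_v$ over the selected vertices strictly preceding $u$ exceeds $1/4$. This sum is independent of whether $u$ is selected. Its mean is at most $k\tau\le1/8$ and its variance is at most $k\tau q_v(u)$. By Chebyshev's inequality, $u$ is rejected by some vertex with probability at most
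\[
\sum_v64k\tau q_v(u)\le256k^2\tau/\alpha\le1/2.
\]
Hence in some outcome at least $\tau n/4=\sigma n$ vertices are selected and not rejected. Let $W$ consist of $\lceil\sigma n\rceil$ of them. Considering the last element of $W$ in the ordering of $v$ gives $\sum_{u\in W}q_v(u)\le1/4+1/4$.
\end{proof}

The \emph{weight} of a family $\cM$ of matchings is $\sum_{M\in\cM}d^{-|M|}$. The next lemma covers any small set by a matching. Statements of this kind go back to Haxell~\cite{Ha}. As we need to count, we use the inductive method of Rosenfeld~\cite{Ro} and of Wanless and Wood~\cite{WW}.

\begin{lemma}\label{lem:cover}
Let $0<\beta\le1$ and $\nu=\beta/(50k^2)$, and let $H$ satisfy $\EXP(\nu,d)$. Suppose that $Q\subseteq V$, that $|Q|\le\nu n$, and that for each $v\in Q$ we are given a set $E_v$ of at least $\beta d$ edges containing $v$. Then the family of matchings $M\subseteq\bigcup_{v\in Q}E_v$ that cover $Q$ has weight at least $(\beta/4)^{|Q|}$.
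\end{lemma}

\begin{proof}
Let $\ell=\beta d/(8k)$. For nonempty $X\subseteq Q$, put
\[
B(X)=X\cup\{u\in V\colon\deg(u,X)>\ell\}.
\]
Every set $X'$ with $|X'|\le2|X|$ satisfies $\deg(X',X')\le6k\nu d|X|<\ell|X|$. It follows that fewer than $|X|$ vertices $u$ have $\deg(u,X)>\ell$, and so $|B(X)|\le2|X|$. Applying the same bound with $X'=B(X)$, we find $v\in X$ with $\deg(v,B(X))\le\ell$.

Removing such vertices one at a time, we obtain an ordering $v_1,\dots,v_q$ of $Q$ with $\deg(v_i,B(X_i))\le\ell$, where $X_i=\{v_1,\dots,v_i\}$. Choose $F_i\subseteq E_{v_i}$ consisting of exactly $t=\lceil\beta d/2\rceil$ edges $f$ for which $f\setminus\{v_i\}$ avoids $B(X_i)$. For every vertex $u$, there are at most $\ell$ pairs $(i,f)$ with $f\in F_i$ and $u\in f\setminus\{v_i\}$. Indeed, if $i$ is the largest index in such a pair, then $u\notin B(X_i)$, and so $\deg(u,X_i)\le\ell$.

For $I\subseteq[q]$, let $N(I)$ count the choices $(f_i)_{i\in I}\in\prod_{i\in I}F_i$ for which the sets $f_i\setminus\{v_i\}$ are pairwise disjoint. We claim that $N(I)\ge(t/2)N(I\setminus\{i\})$ for all $i\in I$, and we use induction on $|I|$. For each $f\in F_i$, at most $k\ell$ pairs $(j,f')$ with $j\in I\setminus\{i\}$ and $f'\in F_j$ are such that $f'\setminus\{v_j\}$ meets $f\setminus\{v_i\}$. Each of these pairs occurs in at most $N(I\setminus\{i,j\})\le(2/t)N(I\setminus\{i\})$ of the choices counted by $N(I\setminus\{i\})$. Therefore
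\[
N(I)\ge(t-2k\ell)N(I\setminus\{i\})\ge(t/2)N(I\setminus\{i\}),
\]
as claimed. In particular, $N([q])\ge(t/2)^q$.

Given a choice counted by $N([q])$, go through $i=1,\dots,q$ and keep $f_i$ unless $v_i$ lies in an edge kept earlier. Since $f_i$ contains none of $v_1,\dots,v_{i-1}$, the kept edges form a matching $M$ that covers $Q$. The index of a kept edge is determined by its first vertex in $Q$, so $M$ arises from at most $t^{q-|M|}$ choices. Thus $\sum_Mt^{-|M|}\ge2^{-q}$. The lemma follows because $1/d\ge\beta/(2t)$ and $|M|\le q$.
\end{proof}

\subsection{Templates}
From now on, let $D=300$. We write $a\in C$ if $a$ is an entry of the tuple $C$. A \emph{transversal} of tuples $C_1,\dots,C_m$ is a set $\{a_1,\dots,a_m\}$ of $m$ distinct elements with $a_i\in C_i$ for all $i$. The following variant of Montgomery's construction~\cite{Mo} tolerates the loss of half of the options at every step.

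\begin{lemma}\label{lem:template}
Let $t\ge2$ be even, and let $Y$ be the disjoint union of sets $Y_1$ and $Y_2$ of sizes $4t$ and $2t$. Let $C_1,\dots,C_{5t}$ be random elements of $Y_1^D\times Y_2^D$. Suppose that, given $C_1,\dots,C_{i-1}$, the tuple $C_i$ is uniformly distributed on a set containing at least half of $Y_1^D\times Y_2^D$.

Then, with positive probability, there are disjoint sets $Y',Z\subseteq Y$ and an integer $r$ with $r\ge t/2$ and $|Z|-r\ge t/2$ such that $Y'\cup Z'$ is a transversal of $C_1,\dots,C_{5t}$ for every $Z'\in\binom Zr$.
\end{lemma}

\begin{proof}
Form a bipartite graph by joining each $i\in[5t]$ to the entries of $C_i$, and let $\Gamma(\cdot)$ denote neighbourhoods in it. We claim that with positive probability both of the following hold.
\begin{enumerate}[label=(\alph*)]
\item Every $I\subseteq[5t]$ with $|I|\le3t$ has at least $|I|$ neighbours in $Y_1$.
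\item There is an edge between any $t/2$ indices and any $t/2$ elements of $Y$.
\end{enumerate}
By successive conditioning, (a) fails with probability at most
\[
\sum_{s=1}^{3t}\binom{5t}s\binom{4t}s\Big(2\Big(\frac s{4t}\Big)^D\Big)^s\le\sum_{s\ge1}\big(20(3/4)^{D-2}\big)^s<\frac14.
\]
A set of $t/2$ elements of $Y$ contains at least a sixteenth of $Y_1$ or of $Y_2$. Hence (b) fails with probability at most $2^{11t}(2(15/16)^D)^{t/2}<1/4$. Fix an outcome in which (a) and (b) hold.

Among the sets $B\subseteq Y$ with $|B|\le4t$, choose one maximizing $|B|-|\Gamma(B)|$. The maximum is nonnegative, while by (b) any set of at least $t/2$ elements has more than $9t/2$ neighbours. So $|\Gamma(B)|\le|B|<t/2$. Every $I\subseteq\Gamma(B)$ has at least $|I|$ neighbours in $B$, since otherwise deleting these neighbours from $B$ would contradict maximality. By Hall's theorem, $\Gamma(B)$ can be matched onto a set $B'\subseteq B$. Put
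\[
Y'=B'\cup(Y_1\setminus B),\qquad Z=Y_2\setminus B,\qquad r=5t-|Y'|.
\]
Then $r=t-|\Gamma(B)|+|B\cap Y_1|\ge t/2$ and $|Z|-r=t-|B|+|\Gamma(B)|\ge t/2$.

Let $Z'\in\binom Zr$. It remains to find a perfect matching between $[5t]\setminus\Gamma(B)$ and $(Y_1\setminus B)\cup Z'$. The two sides have the same size, which is at most $5t$, so it suffices to check Hall's condition for sets of size at most $3t$ on both sides. For sets of indices it follows from~(a), because these indices have no neighbours in $B$. For a set $X$ on the other side we have $|B\cup X|\le4t$, so the maximality of $B$ gives $|\Gamma(X)\setminus\Gamma(B)|\ge|X|$.
\end{proof}

\section{The Intersection Lemma and a corollary}\label{sec:int}

\subsection{The Intersection Lemma}
Let $H=(V,E)$ be a $k$-graph and let $U\subseteq V$ have size $N$. The \emph{density} of a family $\cF\subseteq\binom Uj$ is $\mu(\cF)=|\cF|/\binom Nj$. For $a\in V\setminus U$, define
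\begin{align*}
\cF^+&=\{S\cup f\colon S\in\cF,\ f\subseteq U\setminus S,\ f\in E\}\subseteq\tbinom U{j+k},\\
\cF^a&=\{S\cup f\colon S\in\cF,\ f\subseteq U\setminus S,\ f\cup\{a\}\in E\}\subseteq\tbinom U{j+k-1}.
\end{align*}
The next lemma says that if $\cF^+$ is hardly denser than $\cF$, then most of the families $\cF^a$ almost contain one common family. It is essential that all errors are relative to $\mu(\cF)$, which will be exponentially small.

\begin{lemma}[Intersection Lemma]\label{lem:int}
For all $k\ge2$ and $0<\eta,\rho\le1/4$ there is $\eps>0$ such that the following holds for sufficiently large $n$. Let $H$ be an $n$-vertex $k$-graph satisfying $\DISC(\eps,p)$, and let $U,Y\subseteq V$ be disjoint sets of size at least $\rho n$. Let $N=|U|$ and $\rho N\le j\le N/2-k$.

If $\cF\subseteq\binom Uj$ satisfies $\mu(\cF^+)\le(1+\eta)\mu(\cF)$, then there is $\cJ\subseteq\binom U{j+k-1}$ with
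\[
\mu(\cJ)\ge(1-2\eta)\mu(\cF)\qquad\text{and}\qquad\frac1{|Y|}\sum_{a\in Y}\mu(\cJ\setminus\cF^a)\le3\eta\mu(\cF).
\]
\end{lemma}

The proof rests on a mixing inequality for families of sets. Let $1\le s\le k$. We call $\omega\colon U^s\to\mathbb R_{\ge0}$ \emph{$\delta$-uniform} if it vanishes on tuples with a repeated entry and
\[
\Big|\sum_{x\in A_1\times\dots\times A_s}\omega(x)-\prod_{i=1}^s\frac{|A_i|}N\Big|\le\delta\qquad\text{for all }A_1,\dots,A_s\subseteq U.
\]
In set operations we identify a tuple with the set of its entries. For $\cF\subseteq\binom Uj$ and $\cG\subseteq\binom U{j+s}$, put
\[
P_\omega(\cF,\cG)=\binom{N-s}j^{-1}\sum_{x\in U^s}\omega(x)\,\big|\{S\in\cF\colon S\cap x=\emptyset,\ S\cup x\in\cG\}\big|.
\]
Let $\omega_0$ be the uniform probability distribution on the tuples with distinct entries, and write $P=P_{\omega_0}$. Thus $P(\cF,\cG)$ is the probability that $S\in\cF$ and $T\in\cG$, where $S\subset T$ is a uniformly random nested pair of sets of sizes $j$ and $j+s$. If $N\ge k^2/\delta$, then $\omega_0$ is $\delta$-uniform. For $\rho\le1/4$ and $\rho N\le j\le N/2-k$ we have
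\begin{equation}\label{eq:binom}
\frac{\binom{N-s}j}{\binom Nj}=\prod_{i=0}^{s-1}\frac{N-j-i}{N-i}\ge\rho^k,\qquad
\frac{\binom{N-s}j}{\binom N{j+s}}=\prod_{i=0}^{s-1}\frac{j+s-i}{N-i}\ge\rho^k.
\end{equation}

\begin{proposition}\label{prop:mix}
Let $0<\rho\le1/4$, $\rho N\le j\le N/2-k$ and $N\ge k^2/\delta$, and put $\xi=2\delta(2/\rho)^k$. If $\omega$ is $\delta$-uniform, then for all $\cF\subseteq\binom Uj$ and $\cG\subseteq\binom U{j+s}$,
\begin{enumerate}[label=\upshape(\roman*)]
\item $\big|P_\omega\big(\cF,\binom U{j+s}\big)-\mu(\cF)\big|\le\xi\mu(\cF)$,
\item $|P_\omega(\cF,\cG)-P(\cF,\cG)|\le\xi\sqrt{\mu(\cF)\mu(\cG)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sum of $\omega-\omega_0$ over any box $A_1\times\dots\times A_s$ is at most $2\delta$ in absolute value. Applying this to the boxes $(U\setminus S)^s$ with $S\in\cF$ and using~\eqref{eq:binom} gives~(i).

For (ii), regard the subsets of $U$ as the group $\mathbb F_2^U$ under symmetric difference. If $|S|=j$ and $x$ has $s$ distinct entries, then $|S\triangle x|=j+s$ if and only if $S\cap x=\emptyset$. Hence
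\[
\binom{N-s}j\big(P_\omega(\cF,\cG)-P(\cF,\cG)\big)=\sum_{S\subseteq U}1_\cF(S)\,(K1_\cG)(S),
\]
where
\[
(Kg)(S)=\sum_x(\omega-\omega_0)(x)\,g(S\triangle x).
\]
The characters $S\mapsto(-1)^{|S\cap R|}$, for $R\subseteq U$, form an orthogonal basis of eigenvectors of~$K$. The corresponding eigenvalues are
\[
\sum_x(\omega-\omega_0)(x)\,(-1)^{|x\cap R|}.
\]
The sign $(-1)^{|x\cap R|}$ is constant on each of the $2^s$ boxes whose sides are $R$ or $U\setminus R$. So $K$ has operator norm at most $2^{s+1}\delta$, and the sum above involving $1_\cF$ and $1_\cG$ is at most $2^{s+1}\delta\sqrt{|\cF||\cG|}$ in absolute value. Now (ii) follows from~\eqref{eq:binom}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:int}]
Choose $\delta$ so that $\xi=2\delta(2/\rho)^k$ equals $\eta/6$, and let $\eps=\delta\rho^k$. Write $\mu=\mu(\cF)$.

Define $\omega$ on $U^k$ by $\omega(x)=1/(pN^k)$ if $x$ forms an edge and $\omega(x)=0$ otherwise. By $\DISC(\eps,p)$, this function is $\delta$-uniform. The definition of $\cF^+$ gives $P_\omega(\cF,\cF^+)=P_\omega\big(\cF,\binom U{j+k}\big)$. Since $\mu(\cF^+)\le2\mu$, the two parts of Proposition~\ref{prop:mix} yield
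\[
P(\cF,\cF^+)\ge(1-3\xi)\mu.
\]
Let $S\subset S'\subset T$ be a uniformly random chain of subsets of $U$ of sizes $j$, $j+k-1$ and $j+k$. Then
\begin{equation}\label{eq:stable}
\Pr\big[1_\cF(S)\ne1_{\cF^+}(T)\big]=\mu+\mu(\cF^+)-2P(\cF,\cF^+)\le(\eta+6\xi)\mu=2\eta\mu.
\end{equation}

Put $z(S')=\Pr[S\in\cF\mid S']$, and let $\cJ$ be the family of those $S'$ with $z(S')\ge1/2$. Given $S'$, the sets $S$ and $T$ are independent. The conditional probability of the event in~\eqref{eq:stable} is therefore at least $\min\{z(S'),1-z(S')\}$. This minimum is the conditional probability that $1_\cF(S)\ne1_\cJ(S')$. Hence $\Pr[1_\cF(S)\ne1_\cJ(S')]\le2\eta\mu$, and so
\begin{equation}\label{eq:J}
|\mu(\cJ)-\mu|\le2\eta\mu\qquad\text{and}\qquad\mu(\cJ)-P(\cF,\cJ)\le2\eta\mu.
\end{equation}

Now let $s=k-1$ and define $\omega'$ on $U^s$ by
\[
\omega'(x)=\frac{e(Y,\{x_1\},\dots,\{x_s\})}{p|Y|N^s}.
\]
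This function is $\delta$-uniform as well. For $S'\in\cJ$, let $Y(S')=\{a\in Y\colon S'\in\cF^a\}$. If $x\subseteq S'$ and $S'\setminus x\in\cF$, then every $a\in Y$ that forms an edge with $x$ belongs to $Y(S')$. The total $\omega'$-weight of such tuples $x$ is therefore at most
\[
\frac{e(Y(S'),S',\dots,S')}{p|Y|N^s}\le\frac{|Y(S')|}{|Y|}\Big(\frac{j+s}N\Big)^s+\delta\le\frac{|Y(S')|}{|Y|}\,\kappa+2\delta.
\]
Here $\kappa=\binom{N-s}j/\binom N{j+s}$ is the $\omega_0$-measure of $(S')^s$, and the last step uses that $\omega_0$ is $\delta$-uniform. Summing over $S'\in\cJ$ and using $\kappa\ge\rho^k$, we obtain
\[
P_{\omega'}(\cF,\cJ)\le\frac1{|Y|}\sum_{a\in Y}\mu(\cJ\cap\cF^a)+\xi\mu(\cJ).
\]
We have $\mu(\cJ)\le2\mu$, so Proposition~\ref{prop:mix}(ii) gives $P_{\omega'}(\cF,\cJ)\ge P(\cF,\cJ)-2\xi\mu$. Together with~\eqref{eq:J}, this shows that
\[
\frac1{|Y|}\sum_{a\in Y}\mu(\cJ\setminus\cF^a)\le\mu(\cJ)-P(\cF,\cJ)+4\xi\mu\le3\eta\mu.\qedhere
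\]
\end{proof}

\subsection{A corollary of the Intersection Lemma}
We use the lemma in the following form, which fits the hypothesis of Lemma~\ref{lem:template}.

\begin{corollary}\label{cor:int}
Let $\eta=1/(200D)$, and let $H$, $U$, $Y$ and $j$ be as in Lemma~\ref{lem:int}. Suppose that $Y$ is partitioned into sets $Y_1$ and $Y_2$ of size at least $|Y|/3$. Then every $\cF\subseteq\binom Uj$ satisfies at least one of the following.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\mu(\cF^+)>(1+\eta)\mu(\cF)$.
\item At least half of the tuples $C\in Y_1^D\times Y_2^D$ satisfy $\mu\big(\bigcap_{a\in C}\cF^a\big)\ge\mu(\cF)/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that (i) fails, and let $\cJ$ be given by Lemma~\ref{lem:int}. For a uniformly random $C$, the expectation of $\mu\big(\cJ\setminus\bigcap_{a\in C}\cF^a\big)$ is at most $2D\cdot3\cdot3\eta\mu(\cF)=0.09\mu(\cF)$. By Markov's inequality, this density is at most $0.18\mu(\cF)$ for at least half of the tuples. As $\mu(\cJ)\ge0.99\mu(\cF)$, statement (ii) follows.
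\end{proof}

\section{Proof of the main result}\label{sec:proof}

We prove the Absorbing Lemma first and then deduce Theorem~\ref{thm:main}. Logarithms are natural.

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Let $\eta=1/(200D)$, and choose $0<\rho\le1/20$ so small that
\begin{equation}\label{eq:rho}
8k\rho+k\cdot\frac{6\rho+2k\rho\log(\ee/\rho)}{\log(1+\eta)}\le\frac14.
\end{equation}
Let $\theta\le5^{-k}$ be at most the constant that Lemma~\ref{lem:int} provides for $k$, $\eta$ and $\rho$, and let $c=\rho/6$. Put
\[
N=\lfloor n/2\rfloor,\qquad t=2\lceil\rho N/2\rceil,\qquad j_0=k\lceil\rho N\rceil.
\]
Fix disjoint sets $U,Y_1,Y_2\subseteq V$ of sizes $N$, $4t$ and $2t$, and let $Y=Y_1\cup Y_2$.

We run a process whose state consists of tuples $C_1,\dots,C_i\in Y_1^D\times Y_2^D$ and a nonempty family $\cF\subseteq\binom Uj$ with the following property.
\begin{itemize}
\item[$(*)$] For every $S\in\cF$ and every transversal $R$ of $C_1,\dots,C_i$, the $k$-graph $H[S\cup R]$ has a perfect matching.
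\end{itemize}
By Fact~\ref{fact:basic}, every set of at least $N/2$ vertices spans an edge. So $H[U]$ has a matching with exactly $j_0$ vertices. We start with $i=0$ and $j=j_0$, and we let the vertex set of this matching be the only member of $\cF$. Then $\mu(\cF)\ge(\ee/\rho)^{-j_0}$.

While $i<5t$, we apply Corollary~\ref{cor:int} to $\cF$ and take one of two steps.
\begin{itemize}
\item \emph{Growth step.} If alternative (i) holds, replace $\cF$ by $\cF^+$.
\item \emph{Intersection step.} Otherwise, choose $C_{i+1}$ uniformly at random among the tuples that satisfy the inequality in (ii), and replace $\cF$ by $\bigcap_{a\in C_{i+1}}\cF^a$.
\end{itemize}
A growth step clearly preserves $(*)$. For an intersection step, take $S'$ in the new family and a transversal $R\cup\{a\}$ of $C_1,\dots,C_{i+1}$, where $a$ represents $C_{i+1}$. Since $S'\in\cF^a$, the set $S'\cup R\cup\{a\}$ is the disjoint union of an edge and a set $S\cup R$ with $S\in\cF$. So $(*)$ is preserved in this case too.

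We must check that $j$ stays in the range allowed by Corollary~\ref{cor:int}. After $g$ growth steps and $i\le5t\le6\rho N$ intersection steps we have
\[
1\ge\mu(\cF)\ge(1+\eta)^g\,2^{-i}\,(\ee/\rho)^{-j_0}.
\]
As $j_0\le2k\rho N$, this gives $g\log(1+\eta)\le\big(6\rho+2k\rho\log(\ee/\rho)\big)N$. By~\eqref{eq:rho},
\[
\rho N\le j\le j_0+k(i+g)\le N/4.
\]
Hence the process can always continue, and it ends with $i=5t$ and a nonempty family~$\cF$.

The tuples $C_1,\dots,C_{5t}$ satisfy the hypothesis of Lemma~\ref{lem:template}. Fix an outcome for which that lemma provides $Y'$, $Z$ and $r$, and note that $t/2\ge cn$. Choose any $S$ in the final family and put $A=S\cup Y'$. For every $Z'\in\binom Zr$ the set $Y'\cup Z'$ is a transversal, so $H[A\cup Z']$ has a perfect matching by~$(*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $m=n/k$. We begin with the upper bound. Choosing the edges of a perfect matching one at a time and using Fact~\ref{fact:basic}, we get
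\[
m!\,\Phi(H)\le\prod_{i=1}^m\big((i/m)^k+\eps\big)dm.
\]
Since $m!\ge(m/\ee)^m$, it follows that
\[
\Phi(H)^{1/m}\le\ee d\,\exp\Big(\int_0^1\log(x^k+\eps)\,\mathrm dx+o(1)\Big)
\]
as $m\to\infty$. The integral tends to $-k$ as $\eps\to0$, which proves the upper bound.

For the lower bound, let $c$ and $\theta$ be given by Lemma~\ref{lem:absorb}. Let $\sigma>0$ be sufficiently small in terms of $k$, $\alpha$ and $\gamma$, and put
\[
\zeta=c\sigma,\qquad\beta=\frac{\zeta^{k-1}}2,\qquad\nu=\frac\beta{50k^2},\qquad\eps_1=\frac{\theta\sigma^k}2,\qquad d_0=\frac{5k^2}{\eps_1^2}.
\]
In particular, $\beta\le\alpha/2$ and $k\nu\le\zeta\le\sigma$. Let $\eps$ be sufficiently small in terms of all these constants, and let $n$ be large. Some pair of vertices lies in an edge, so Fact~\ref{fact:basic} gives $d\ge1/(2k\eps)\ge d_0$. Let $W$ be the set given by Lemma~\ref{lem:thin}.

For existence alone we could apply the Absorbing Lemma to $H[W]$. In order to count, we apply it to a random subhypergraph. Form $H'$ by keeping each edge of $H$ independently with probability $d_0/d$, and put $p'=pd_0/d$. For fixed $A_1,\dots,A_k$, the number $e_{H'}(A_1,\dots,A_k)$ is a sum of independent variables in $[0,k!]$, and its mean is at most $2p'n^k$. By Bernstein's inequality, it deviates from its mean by more than $\eps_1p'n^k$ with probability at most
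\[
2\exp\Big(-\frac{\eps_1^2d_0n}{5k}\Big)=2\ee^{-kn}.
\]
There are $2^{kn}$ choices of the sets. So, with probability at least $1/2$, the $k$-graph $H'$ satisfies $\DISC(2\eps_1,p')$, and then $H'[W]$ satisfies $\DISC(\theta,p')$.

Fix such an outcome. Lemma~\ref{lem:absorb} gives disjoint sets $A,Z\subseteq W$ and an integer $r$ with $r\ge\zeta n$ and $|Z|-r\ge\zeta n$ such that $H'[A\cup Z']$ has a perfect matching for all $Z'\in\binom Zr$. In particular, $k$ divides $|A|+r$.

Let $Q$ be the set of vertices $v\notin A\cup Z$ that lie in fewer than $\beta d$ edges $f\in E$ with $f\setminus\{v\}\subseteq Z$. By $\DISC(\eps,p)$,
\[
2\beta pn^{k-1}|Q|-\eps pn^k\le e(Q,Z,\dots,Z)\le\beta pn^{k-1}|Q|,
\]
and hence $|Q|\le\eps n/\beta\le\nu n$. We now build a matching of $H$ in four stages. At each stage we bound from below the weight of the available choices, uniformly over the earlier choices.

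\smallskip\noindent\textbf{Stage 1.}
By the choice of $W$, each $v\in Q$ lies in at least $\alpha d/2\ge\beta d$ edges whose other vertices avoid $W$. By Lemma~\ref{lem:cover}, we can cover $Q$ by a matching $M_1$ of such edges, and the choices have weight at least $(\beta/4)^{\nu n}$. The matching $M_1$ avoids $A\cup Z$ and has at most $k\nu n$ vertices.

\smallskip\noindent\textbf{Stage 2.}
At least $(1-3\sigma)n$ vertices lie outside $A\cup Z\cup V(M_1)$. We remove edges from this set one at a time, until a set $R$ of at most $\nu n$ vertices remains. The removed edges form a matching $M_2$, whose size $s$ satisfies $(1-4\sigma)m\le s\le m$.

When $xn>\nu n$ vertices remain, Fact~\ref{fact:basic} gives at least $(1-\sigma)x^kdm$ available edges. The numbers $\lfloor xm\rfloor$ at the different steps are distinct elements of $[m]$. So the product of the values $x^k$ is at least $(m!/m^m)^k\ge\ee^{-km}$. As $m^s/s!\ge\ee^s/(3\sqrt m)$, the choices for $M_2$ have weight at least
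\[
(1-\sigma)^m\,\ee^{-km}\,\frac{m^s}{s!}\ge\frac{(1-\sigma)^m\,\ee^{(1-k-4\sigma)m}}{3\sqrt m}.
\]

\smallskip\noindent\textbf{Stage 3.}
The set $R$ is disjoint from $Q$. By Lemma~\ref{lem:cover}, we can cover it by a matching $M_3$ in which every edge has one vertex in $R$ and the others in $Z$. The choices have weight at least $(\beta/4)^{\nu n}$. The matching $M_3$ uses at most $k\nu n\le|Z|-r$ vertices of $Z$.

\smallskip\noindent\textbf{Stage 4.}
The uncovered vertices now form a set $A\cup Z^*$ with $Z^*\subseteq Z$ and $|Z^*|\ge r$. Since $k\mid n$, we have $|Z^*|\equiv r\pmod k$. We remove edges from $Z^*$ one at a time until exactly $r$ vertices remain, and we call the resulting matching $M_4$. There are $s'\le\sigma n\le m$ steps, and at each of them at least $\zeta^kdm/2$ edges are available. So the choices have weight at least $(\zeta^km/2)^{s'}/s'!\ge(\zeta^k/2)^{\sigma n}$.

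\smallskip
The matching $M=M_1\cup\dots\cup M_4$ determines its four parts, by the way in which its edges meet $Q$ and $Z$. The matchings $M$ obtained in this way therefore have total weight at least
\[
L=(\beta/4)^{2\nu n}\,(\zeta^k/2)^{\sigma n}\,\frac{(1-\sigma)^m\,\ee^{(1-k-4\sigma)m}}{3\sqrt m}.
\]
Each of them leaves uncovered a set $A\cup Z'$ with $Z'\in\binom Zr$. So it extends to a perfect matching of $H$ by a matching $M'\subseteq E(H')$ with $|M'|\le\sigma n$. This proves that $H$ has a perfect matching.

To count, consider all ways of splitting a perfect matching of $H$ into parts $M$ and $M'$ with $|M'|\le\sigma n$. Let $\Xi$ be the sum of $d^{-|M|}$ over those splittings for which $M'\subseteq E(H')$. We have shown that $\Xi\ge L$ with probability at least $1/2$. On the other hand,
\[
\EE\,\Xi=\Phi(H)\sum_{i\le\sigma n}\binom mi d^{-(m-i)}\Big(\frac{d_0}d\Big)^i\le\Phi(H)\,d^{-m}\Big(\frac{\ee d_0}\sigma\Big)^{\sigma n}.
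\]
Consequently,
\[
\Phi(H)\ge\frac12\,d^m\,L\,\Big(\frac{\ee d_0}\sigma\Big)^{-\sigma n}.
\]
Each of $\zeta$, $\beta$, $\nu$ and $1/d_0$ is a positive power of $\sigma$ times a constant depending only on $k$. For sufficiently small $\sigma$ and large $n$, the right-hand side is thus at least $\big((1-\gamma)d\,\ee^{1-k}\big)^m$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

A $k$-graph in which every pair of vertices lies in exactly one edge is $d$-regular with $d=(n-1)/(k-1)$, and it satisfies $\EXP(0,d)$. By Theorem~\ref{thm:main}, every large Steiner system of this kind with $k\mid n$ and small discrepancy has a perfect matching. For random Steiner triple systems, the existence and the count are due to Kwan~\cite{Kw}.

The theorem also gives new proofs of two known results. First, routine applications of Chernoff's bound show that the binomial random $k$-graph with $d\ge C\log n$ is, with high probability, a $(d,1/2,\eps)$-expander when $C$ is large. This recovers the threshold of Johansson, Kahn and Vu~\cite{JKV}.

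Second, let $G$ be an $(n,\Delta,\lambda)$-graph with $\lambda\le\eps\Delta^2/(3n)$. Let $H$ be the $3$-graph of its triangles, and put $q=\Delta/n$ and $p=q^3$. By the expander mixing lemma, all degrees in $H$ are $(1\pm\eps)d$. Write $x_i(a)=|N_G(a)\cap A_i|$. The same lemma gives
\[
e_H(A_1,A_2,A_3)=q\sum_{a\in A_3}x_1(a)x_2(a)\pm\lambda\Delta\sqrt{|A_1||A_2|}.
\]
Since $\|x_i-q|A_i|\|_2\le\lambda\sqrt{|A_i|}$ and $\|x_i\|_2\le\Delta\sqrt{|A_i|}$, the sum equals $q^2|A_1||A_2||A_3|\pm2\lambda\Delta\sqrt{|A_1||A_2|}$. So~\eqref{eq:mixing} holds, and $G$ has a triangle factor if $n$ is large and divisible by~$3$. This was conjectured by Krivelevich, Sudakov and Szab\'o and first proved by Morris~\cite{Mor}.

Two questions remain open. Our absorbing set is chosen from an exponentially large family, and we do not know whether a perfect matching in a $(d,\alpha,\eps)$-expander can be found in polynomial time. It is also natural to ask whether the same hypotheses force a loose Hamilton cycle when $k-1$ divides $n$. For $(n,d,\eps d)$-graphs, Hamiltonicity was proved in~\cite{DMMPS}.

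\begin{thebibliography}{99}

\bibitem{BH} Y.~Bilu and S.~Hoory, \emph{On codes from hypergraphs}, European J. Combin. \textbf{25} (2004), 339--354.

\bibitem{CGW} F.~Chung, R.~Graham and R.~Wilson, \emph{Quasi-random graphs}, Combinatorica \textbf{9} (1989), 345--362.

\bibitem{CFZ} D.~Conlon, J.~Fox and Y.~Zhao, \emph{Extremal results in sparse pseudorandom graphs}, Adv. Math. \textbf{256} (2014), 206--290.

\bibitem{CFMR} C.~Cooper, A.~Frieze, M.~Molloy and B.~Reed, \emph{Perfect matchings in random $r$-regular, $s$-uniform hypergraphs}, Combin. Probab. Comput. \textbf{5} (1996), 1--14.

\bibitem{DK} P.~Devlin and J.~Kahn, \emph{Perfect fractional matchings in $k$-out hypergraphs}, Electron. J. Combin. \textbf{24} (2017), P3.60.

\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov, \emph{Hamiltonicity of expanders: optimal bounds and applications}, arXiv:2402.06603.

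\bibitem{EMM} S.~Eberhard, F.~Manners and R.~Mrazovi\'c, \emph{Transversals in quasirandom latin squares}, arXiv:2209.02180.

\bibitem{EGJ} S.~Ehard, S.~Glock and F.~Joos, \emph{Pseudorandom hypergraph matchings}, arXiv:1907.09946.

\bibitem{FR} P.~Frankl and V.~R\"odl, \emph{Near perfect coverings in graphs and hypergraphs}, European J. Combin. \textbf{6} (1985), 317--326.

\bibitem{FW} J.~Friedman and A.~Wigderson, \emph{On the second eigenvalue of hypergraphs}, Combinatorica \textbf{15} (1995), 43--65.

\bibitem{HHM} H.~H\`an, J.~Han and P.~Morris, \emph{Factors and loose Hamilton cycles in sparse pseudo-random hypergraphs}, arXiv:2001.07254.

\bibitem{Ha} P.~E.~Haxell, \emph{A condition for matchability in hypergraphs}, Graphs Combin. \textbf{11} (1995), 245--248.

\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, \emph{Factors in random graphs}, Random Structures Algorithms \textbf{33} (2008), 1--28.

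\bibitem{KMST} Y.~Kohayakawa, G.~O.~Mota, M.~Schacht and A.~Taraz, \emph{Counting results for sparse pseudorandom hypergraphs~I}, European J. Combin. \textbf{65} (2017), 276--287.

\bibitem{KRS} Y.~Kohayakawa, V.~R\"odl and P.~Sissokho, \emph{Embedding graphs with bounded degree in sparse pseudorandom graphs}, Israel J. Math. \textbf{139} (2004), 93--137.

\bibitem{Ko} P.~K.~Kothari, \emph{Kikuchi graphs of random hypergraphs are approximately Johnson}, arXiv:2606.08597.

\bibitem{KS} M.~Krivelevich and B.~Sudakov, \emph{Pseudo-random graphs}, More sets, graphs and numbers, Bolyai Soc. Math. Stud. \textbf{15}, Springer, 2006, 199--262.

\bibitem{Kw} M.~Kwan, \emph{Almost all Steiner triple systems have perfect matchings}, Proc. Lond. Math. Soc. \textbf{121} (2020), 1468--1495.

\bibitem{LM} J.~Lenz and D.~Mubayi, \emph{Perfect packings in quasirandom hypergraphs~I}, J. Combin. Theory Ser.~B \textbf{119} (2016), 155--177.

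\bibitem{Lu} Z.~Luria, \emph{New bounds on the number of $n$-queens configurations}, arXiv:1705.05225.

\bibitem{Mo} R.~Montgomery, \emph{Spanning trees in random graphs}, Adv. Math. \textbf{356} (2019), 106793.

\bibitem{Mor} P.~Morris, \emph{Clique factors in pseudorandom graphs}, arXiv:2101.05092.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{A Dirac-type theorem for $3$-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.

\bibitem{Ro} M.~Rosenfeld, \emph{Another approach to non-repetitive colorings of graphs of bounded degree}, Electron. J. Combin. \textbf{27} (2020), P3.43.

\bibitem{Sz} E.~Szemer\'edi, \emph{On sets of integers containing no four elements in arithmetic progression}, Acta Math. Acad. Sci. Hungar. \textbf{20} (1969), 89--104.

\bibitem{Th} A.~Thomason, \emph{Pseudorandom graphs}, Random graphs '85, North-Holland Math. Stud. \textbf{144}, 1987, 307--331.

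\bibitem{WW} I.~M.~Wanless and D.~R.~Wood, \emph{A general framework for hypergraph coloring}, SIAM J. Discrete Math. \textbf{36} (2022), 1663--1677.

\bibitem{WEM} A.~S.~Wein, A.~El~Alaoui and C.~Moore, \emph{The Kikuchi hierarchy and tensor PCA}, Proc. 60th IEEE Symposium on Foundations of Computer Science, 2019, 1446--1468.

\end{thebibliography}

\end{document}
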